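\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eo}{\mathbf{e}_1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{\normalfont\Large Heat kernel estimates for reflected rough differential equations\\ driven by fractional Brownian motion}
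\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study differential equations with smooth elliptic coefficients, driven by a fractional Brownian motion with Hurst parameter $H>\frac14$ and reflected in a smooth bounded domain $D\subset\R^e$. We prove that the solution started from $x$ has a smooth density at each time $t>0$. For $t\le1$, this density is bounded above and below by expressions of the form
\[
C\,t^{-eH}\Big(1\wedge\frac{\operatorname{dist}(y,\partial D)}{t^H}\Big)^{\frac1H-2}\exp\Big(-c\,\frac{|x-y|^2}{t^{2H}}\Big).
\]
For $t\geq1$ it is comparable to $\operatorname{dist}(y,\partial D)^{\frac1H-2}$, uniformly in $t$. For additive noise the results hold for all $H\in(0,1)$. In particular, they establish the boundary exponent conjectured in the physics literature for reflected fractional Brownian motion.
\end{abstract}

\noindent{\sl MSC2020 Subject Classification\/}: 60G22, 60H10, 60L20.

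\section{Introduction}

Let $D\subset\R^e$ be a smooth domain with inward unit normal $\nu$, and let $B$ be a $d$-dimensional fractional Brownian motion (fBm) with Hurst parameter $H$. The Skorokhod problem with coefficients $b$ and $\sigma$ asks for a path $Y$ in $\overline D$ and a path $K$ of finite variation $|K|$ such that
\begin{equation}\label{eq:SP}
\begin{aligned}
&Y_t=x+\int_0^tb(Y_s)\,ds+\int_0^t\sigma(Y_s)\,dB_s+K_t,\\
&K_t=\int_0^t\nu(Y_s)\,d|K|_s,\qquad |K|_t=\int_0^t\one_{\{Y_s\in\partial D\}}\,d|K|_s .
\end{aligned}
\end{equation}
When $H=\frac12$, $Y$ is a reflected diffusion, as constructed by Lions and Sznitman \cite{LS} and Saisho \cite{Saisho}. In the elliptic case its density solves a parabolic boundary value problem, and lies between two Gaussian kernels up to the boundary. This paper determines what replaces these estimates when $H\ne\frac12$, where neither the Markov property nor such an equation is available.

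For $H>\frac12$, solutions were constructed by Ferrante and Rovira \cite{FR}. For rough paths of H\"older regularity larger than $\frac13$, Aida \cite{Aida} proved existence in general domains. Deya, Gubinelli, Hofmanov\'a and Tindel \cite{DGHT} proved uniqueness on the half-line, and Richard, Tanr\'e and Torres \cite{RTT} treated moving barriers by penalisation. Gassiat \cite{Gassiat} showed that uniqueness may fail in higher dimension when $\sigma$ degenerates.

Much less is known about the law of the solution. In \cite{RTT}, its restriction to $(0,\infty)$ is shown to be absolutely continuous when $D$ is the half-line, $\sigma$ is constant and $H\ge\frac12$. The authors leave open the case of non-constant $\sigma$ and the properties of the density. Besal\'u, M\'arquez-Carreras and Rovira \cite{BMR} obtained a density for reflected delay equations with $H>\frac12$. Without reflection, smoothness of the density is due to Cass, Hairer, Litterer and Tindel \cite{CHLT}, and upper bounds are given in \cite{BNOT}. Gaussian lower bounds for systems are proven in \cite{BKT} for $H>\frac12$, and a lower bound in the range $|x-y|\le t^H$ is proven in \cite{GOT} for $H>\frac14$.

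Simulations show that the boundary has a strong effect. Wada and Vojta \cite{WV} found that reflected fBm accumulates at the wall when $H>\frac12$ and is depleted there when $H<\frac12$. They conjectured that the density behaves like the distance to the wall raised to the power $\frac1H-2$. Vojta et al.\ \cite{Vojta} extended the study to stationary densities and higher dimensions. The rigorous results in this direction concern fBm reflected on the half-line and started from $0$, whose value at time $1$ has the law of $\max_{[0,1]}B$. This law is smooth on $(0,\infty)$ \cite{LN}, and Molchan \cite{Molchan} proved that it gives mass $\eps^{1/H-1+o(1)}$ to $[0,\eps]$. The error term was improved in \cite{AGP}, logarithmic barriers were treated in \cite{AB}, and M\"onch \cite{Moench} recently obtained an exact equivalent for $H<\frac12$.

We prove that the density exists, is smooth, and satisfies matching upper and lower bounds up to the boundary (Theorems~\ref{th:main} and~\ref{th:long}). This holds in any dimension, for multiplicative noise, and for all $H>\frac14$. The bounds have no logarithmic loss. They apply to every adapted solution, so no uniqueness result is needed.

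The proof never differentiates the reflected solution with respect to the noise. It has three main ingredients. First, we rotate the Brownian motion which generates $B$ by a matrix depending on $Y$. This produces an exact fBm whose first component drives the distance to the boundary, up to a more regular error. Being close to $\partial D$ then becomes a persistence event for this component. Second, we show by log-concavity that moving the barrier by an amount summable over dyadic scales changes a persistence probability only by a bounded factor. This absorbs the error. Third, we show that the tangential position has a bounded density \emph{conditionally on} the persistence event. For this we iterate over all scales the one-step Gaussian approximation of Fournier and Printems \cite{FP} and Debussche and Romito \cite{DR}.

\paragraph{Organisation of the paper.} Section~\ref{sec:prelim} gives the setting and the main results. The persistence estimates are proven in Section~\ref{sec:pers}, and interior smoothness in Section~\ref{sec:int}. Section~\ref{sec:bdry} contains the estimates near the boundary. In Section~\ref{sec:gauss} we add the Gaussian factors and conclude. Three technical proofs are collected in Appendix~\ref{app}.

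\paragraph{Notations.} Unless stated otherwise, $C$ and $c$ are positive constants which depend only on $H,D,b,\sigma$, and $f\asymp g$ means $cg\le f\le Cg$. An inequality involving $C_N$ holds for every integer $N$. We write $\delta f_{s,t}=f_t-f_s$, and $|K|_{s,t}$ is the variation of $K$ on $[s,t]$. The signed distance to $\partial D$, positive in $D$, is denoted by $\rho$. We set
\[
\theta=\frac1H-1,\qquad \gamma=\frac{H\wedge(1-H)}8,\qquad
\omega_h(y)=h^{-eH}\Big(1\wedge\frac{\rho(y)}{h^H}\Big)^{\theta-1}.
\]
Note that for $0<h'\le h$,
\begin{equation}\label{eq:weight}
(h'/h)^C\omega_h\le\omega_{h'}\le(h/h')^C\omega_h .
\end{equation}

\section{The reflected equation and main results}\label{sec:prelim}

The following assumption is in force throughout.

\medskip
\noindent\textbf{(A)} \emph{$D$ is a bounded connected open set with $C^\infty$ boundary, or an open half-space. The maps $b:\R^e\to\R^e$ and $\sigma:\R^e\to\R^{e\times d}$ are bounded with bounded derivatives of all orders, and $\sigma\sigma^T\ge cI$. Either $H\in(\frac14,1)$, or $H\in(0,1)$ and $\sigma$ is constant.}

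\subsection{Fractional Brownian motion and its rough path}

Let $(\F_t)_{t\in\R}$ be a complete filtration. Let $W$ be a $d$-dimensional $(\F_t)$-Brownian motion, meaning that $\delta W_{s,t}$ is $\F_t$-measurable and independent of $\F_s$. The fBm \emph{generated by} $W$ is given by
\[
\delta B_{s,t}=\int_\R g_{s,t}(r)\,dW_r,\qquad g_{s,t}(r)=g(t-r)-g(s-r),\qquad g(r)=c_Hr^{H-\frac12}\one_{\{r>0\}},
\]
where $c_H$ is such that $\|g_{s,t}\|_{L^2}=(t-s)^H$.

Fix a smooth non-decreasing function $\psi$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[\frac12,\infty)$. For a suitable constant $c$, the function $\varphi(r)=c\int_{-\infty}^r(r-s)^{1/2-H}\psi''(s)\,ds$ satisfies $g*\varphi=\psi$. It vanishes on $(-\infty,0]$, and $|\varphi(r)|\le C(1+|r|)^{-H-1/2}$ because $\int\psi''=0$. Put $\psi_{s,u}(r)=\psi(\frac{r-s}u)$ and $\varphi_{s,u}(r)=u^{-H-1/2}\varphi(\frac{r-s}u)$. Then
\begin{equation}\label{eq:bump}
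g*\varphi_{s,u}=\psi_{s,u},\qquad\|\varphi_{s,u}\|_{L^2}=u^{-H}\|\varphi\|_{L^2},\qquad|\varphi_{s,u}(r)|\le C|r-s|^{-H-\frac12}.
\end{equation}

\begin{lemma}\label{lem:resample}
The vector $\zeta=u^H\|\varphi\|_{L^2}^{-2}\int\varphi_{s,u}\,dW$ is centred Gaussian with covariance $\|\varphi\|_{L^2}^{-2}I$. It is independent of the $\sigma$-field generated by $\F_s$ and the path $B^\circ_r=\delta B_{s,r}-u^H\psi_{s,u}(r)\zeta$, $r\ge s$.
\end{lemma}

\begin{proof}
The vectors $\zeta$ and $B^\circ_r-\EE[B^\circ_r\mid\F_s]$ are Wiener integrals over $(s,\infty)$, and they are uncorrelated by \eqref{eq:bump}.
\end{proof}

For $H>\frac14$, fix a non-integer $p\in(\frac1H,4)$. Let $\BB$ be the canonical geometric $p$-rough path above $B$ \cite{CQ}, and let $\tn{\cdot}_{[s,t]}$ be the homogeneous $p$-variation norm. Set
\[
\Lambda_{s,t}=\tn\BB_{[s,t]}+(t-s)^H .
\]
We use the following facts from \cite[Section 9.4 and Chapters 10--12, 15]{FV}.
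\begin{enumerate}[label=(R\arabic*)]
\item On compact intervals, the lifts of the piecewise linear interpolations of $B$ converge to $\BB$ in $p$-variation, in probability. The norm of $\BB$ has Gaussian tails, so that by scaling
\begin{equation}\label{eq:tail}
\PP\big(\Lambda_{s,t}>\lambda(t-s)^H\big)\le C\exp(-c\lambda^2).
\end{equation}
\item Let $\mathbf X$ be a geometric $p$-rough path and $U$ a continuous path of finite variation. The Young pairing $(\mathbf X,U)$ and the translation $T_U\mathbf X$ have norm at most $C(\tn{\mathbf X}_{[s,t]}+|U|_{s,t})$ on $[s,t]$. They are continuous in $(\mathbf X,U)$ when $U$ is measured in $q$-variation, for $q>1$ close to $1$.
\item An equation $dy=V(y)\,d\mathbf X$ with $V\in C_b^\infty$ has a unique solution, which is continuous in $\mathbf X$. Its flow is smooth, with derivatives bounded in terms of $w=\tn{\mathbf X}_{[s,t]}$. If $w\le1$, then $|\delta y_{s,t}-V(y_s)\delta X_{s,t}|\le Cw^2$, and the Jacobian of the flow is $I+O(w)$.
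\end{enumerate}
If $H\le\frac14$, then $\sigma$ is constant and no lift is needed. In that case $\BB$ stands for $B$, and $\tn\cdot$ is the usual $p$-variation for some $p>\frac1H$. All the equations below are then ordinary integral equations, for which these facts are elementary.

\subsection{Adapted solutions}

\begin{definition}
A \emph{solution} on a time interval is a pair $(Y,K)$ of continuous paths such that:
\begin{enumerate}[label=(\roman*)]
\item $Y$ takes values in $\overline D$, and $K$ has finite variation;
\item $d|K|$ is carried by $\{s:Y_s\in\partial D\}$, and $dK=\nu(Y)\,d|K|$;
\item $dY=b(Y)\,dt+\sigma(Y)\,d\BB+dK$, as a rough differential equation driven by the Young pairing of $\BB$ with $(t,K)$.
\end{enumerate}
An \emph{adapted solution} is an $(\F_t)$-adapted process which is almost surely a solution. The filtration may be larger than that of $W$.
\end{definition}

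The next two statements are proven in Appendix~\ref{app}. For $H>\frac13$, closely related results are in \cite{Aida}.

\begin{lemma}\label{lem:apriori}
There is $c_0\in(0,1)$ such that any solution satisfies, whenever $\Lambda:=\Lambda_{s,t}\le c_0$,
\begin{gather}
|K|_{s,t}+\sup_{r\in[s,t]}|Y_r-Y_s|\le C\Lambda,\label{eq:ap1}\\
|\delta Y_{s,t}-\sigma(Y_s)\delta B_{s,t}-\delta K_{s,t}|\le C(\Lambda^2+t-s),\label{eq:ap2}\\
|K|_{s,t}\le\sup_{r\in[s,t]}\rho\big(Y_s+\sigma(Y_s)\delta B_{s,r}\big)_-+C(\Lambda^2+t-s).\label{eq:ap3}
\end{gather}
The same holds with any geometric $p$-rough path in place of $\BB$.
\end{lemma}

\begin{proposition}\label{prop:exist}
For each $x\in\overline D$ there is, on some filtered probability space, an adapted solution on $[0,\infty)$ with $Y_0=x$.
\end{proposition}

\subsection{Main results}

\begin{theorem}\label{th:main}
Assume \textup{(A)}, and let $(Y,K)$ be an adapted solution with $Y_0=x\in\overline D$. For every $t>0$, $\PP(Y_t\in\partial D)=0$ and $Y_t$ has a density $p_t\in C^\infty(D)$.

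If $D$ is bounded, there is $C=C(H,D,b,\sigma)$ such that for all $t>0$ and $y\in D$, with $\tau=t\wedge1$,
\begin{equation}\label{eq:main}
\frac1C\exp\Big(-C\frac{|x-y|^2}{\tau^{2H}}\Big)\le\frac{p_t(y)}{\tau^{-eH}\big(1\wedge\rho(y)\tau^{-H}\big)^{\frac1H-2}}\le C\exp\Big(-\frac{|x-y|^2}{C\tau^{2H}}\Big).
\end{equation}
If $D$ is a half-space and $T>0$, then \eqref{eq:main} holds for $t\le T$ and $|x-y|\le T$, with $C$ depending also on $T$.
\end{theorem}

The case of the half-line answers, for smooth elliptic coefficients, the questions on the density raised in \cite{RTT}. In a bounded domain, the boundary behaviour persists for all times and all initial conditions.

\begin{theorem}\label{th:long}
Assume \textup{(A)} with $D$ bounded. For any adapted solution on $[0,\infty)$, with a possibly random initial condition, and any $t\ge1$, $Y_t$ has a density $p_t\in C^\infty(D)$ and
\[
C^{-1}\rho(y)^{\frac1H-2}\le p_t(y)\le C\rho(y)^{\frac1H-2},\qquad y\in D .
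\]
In particular, the marginal law of any stationary adapted solution has a density with these bounds, and so does any weak limit point of the laws of $Y_t$ as $t\to\infty$.
\end{theorem}

\begin{remark}
Taking $b=0$ and $\sigma=I$ gives the exponent of \cite{WV,Vojta} for the Skorokhod reflection, for all $H\in(0,1)$. We do not prove that $\rho^{2-1/H}p_t$ has a limit at the boundary.
\end{remark}

\section{Persistence below a moving barrier}\label{sec:pers}

In this section $Z$ is a one-dimensional fBm on $[0,\infty)$ with $Z_0=0$, for any $H\in(0,1)$. Its covariance $R(u,v)=\frac12(u^{2H}+v^{2H}-|u-v|^{2H})$ is non-negative. We use three classical inequalities.
\begin{itemize}
\item (Pr\'ekopa \cite{Prekopa}) The map $f\mapsto\PP(Z\le f\text{ on }S)$ is log-concave.
\item (Slepian \cite{Slepian}) $\PP(Z\le f\text{ on }S\cup S')\ge\PP(Z\le f\text{ on }S)\,\PP(Z\le f\text{ on }S')$.
\item (Harg\'e \cite{Harge}) If $X$ is a centred Gaussian vector, $\mathcal K$ a convex set with $\PP(X\in\mathcal K)>0$, and $m=\EE[X\mid X\in\mathcal K]$, then $\EE[\Phi(X-m)\mid X\in\mathcal K]\le\EE\Phi(X)$ for every convex $\Phi$.
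\end{itemize}
The last one extends to suprema of countably many linear functionals by monotone convergence.

Let $I_j=(2^j,2^{j+1}]$ for $j\in\mathbb Z$. For a function $f$ on $S\subset(0,\infty)$, set
\[
[f]_S=\sum_j2^{-jH}\sup_{S\cap I_j}|f| .
\]
For $S$ finite, let $L(f)=\log\PP(Z\le f\text{ on }S)$ and $\mu_v=\partial L/\partial f_v\ge0$. Differentiating the Cameron--Martin formula in the direction $R(u,\cdot)$ gives, for every $u\ge0$,
\begin{equation}\label{eq:mean}
m_u:=\EE[Z_u\mid Z\le f\text{ on }S]=-\sum_{v\in S}R(u,v)\mu_v .
\end{equation}

\begin{lemma}\label{lem:barrier}
Let $S$ be finite and $[f]_S\le\kappa$. Then $\sum_{v\in S\cap I_j}\mu_v\le C(1+\kappa)2^{-jH}$ for all $j$. Moreover,
\begin{equation}\label{eq:barrier}
\PP(Z\le f\text{ on }S)\asymp\PP(Z\le0\text{ on }S),
\end{equation}
with constants depending only on $H$ and $\kappa$. The estimate \eqref{eq:barrier} also holds if $S$ is a compact interval and $f$ is piecewise continuous.
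\end{lemma}

\begin{proof}
Put $a=2^{jH}$, $\mu(I_j)=\sum_{S\cap I_j}\mu_v$ and $C_0=2\EE\max_{[0,2]}|Z|$. Suppose that $a\mu(I_j)\ge2(\kappa+C_0+1)$. Since $R\ge a^2/2$ on $I_j\times I_j$, \eqref{eq:mean} gives $m\le-(\kappa+C_0+1)a$ on $I_j$.

By the inequalities of Harg\'e and Markov, $|Z-m|\le C_0a$ on $S\cap I_j$ with conditional probability at least $\frac12$. On that event, $Z\le-(\kappa+1)a\le f-a$ on $S\cap I_j$. Together with the concavity of $L$, this yields
\[
L(f)-\log2\le L(f-a\one_{I_j})\le L(f)-a\mu(I_j),
\]
which contradicts $a\mu(I_j)\geq2$. This proves the first claim.

Applying it to $\lambda f$ for $\lambda\in[0,1]$ and integrating gives $|L(f)-L(0)|\le C(1+\kappa)\kappa$. For an interval, take finite sets increasing to a dense subset which contains the discontinuities of $f$.
\end{proof}

The next proof starts from the time reversal identity used in \cite{AGP}. For $H<\frac12$, conditional means and centred fluctuations under a hard wall are also estimated in \cite{Moench}.

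\begin{lemma}\label{lem:zero}
For $T\ge1$, $\PP(Z\le0\text{ on }[1,T])\asymp T^{H-1}$.
\end{lemma}

\begin{proof}
We may assume that $T=n$ is an integer. Let $S=\{1,\dots,n\}$ and $\alpha=(2H-1)_+<H$. For $|u-u'|\le1$ and $v\ge1$, one has $|R(u,v)-R(u',v)|\le C(1+u)^\alpha v^\alpha$. By \eqref{eq:mean} and Lemma~\ref{lem:barrier}, any barrier with $[f]_S\le\kappa$ therefore satisfies
\begin{equation}\label{eq:meanreg}
|m_u-m_{u'}|\le C_\kappa(1+u)^\alpha\qquad\text{for }|u-u'|\le1 .
\end{equation}

\emph{Step 1: discrete time.} Let $Z_n^*=\max_{0\le i\le n}Z_i$. Since $(Z_{n-i}-Z_n)_i$ has the law of $(Z_i)_i$,
\[
q_n:=\EE Z_n^*-\EE Z^*_{n-1}=\EE\big(-\max_SZ\big)_+ .
\]
The sequence $q_n$ is positive and non-increasing, and $\EE Z_n^*\sim n^H\EE\max_{[0,1]}Z$. Hence $q_n\asymp n^{H-1}$. Put $P_n=\PP(Z\le0\text{ on }S)$. By \eqref{eq:barrier}, $q_n\ge\PP(Z\le-1\text{ on }S)\ge cP_n$. By \eqref{eq:meanreg} with $f=0$ and $u'=0$, $q_n\le-m_1P_n\le CP_n$. Thus $P_n\asymp n^{H-1}$, which gives the upper bound.

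\emph{Step 2: continuous time.} Fix $\beta\in(\alpha,H)$ and take $f_i=-i^\beta$. Then $[f]_S\le C$, so $\PP(Z\le f\text{ on }S)\ge cP_n$. Let
\[
\Phi(z)=\sup_{i\ge i_0}\ i^{-\beta}\sup_{u\in[i,i+1]}|z_u-z_i| .
\]
For $q>1/\beta$ one has $\EE\Phi(Z)^q\le C_q\sum_{i\ge i_0}i^{-\beta q}$. Using also \eqref{eq:meanreg}, we can fix $i_0$ independently of $n$ so that $\EE\Phi(Z)\le\frac14$ and $\Phi(m)\le\frac12$.

By Harg\'e's inequality, $\Phi(Z)\le1$ with probability at least $\frac12$ given $\{Z\le f\text{ on }S\}$. In that case $Z\le0$ on $[i_0,n]$. Finally $\PP(Z\le0\text{ on }[1,i_0])>0$, by continuity and Slepian's inequality applied to short subintervals. One more application of Slepian's inequality gives the lower bound.
\end{proof}

\begin{proposition}\label{prop:window}
Let $0<v\le w$, and let $f$ be continuous on $[v,w]$ with $[f]_{(v,w]}\le\kappa$. There are $C,c>0$, depending only on $H$ and $\kappa$, such that
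\[
\PP\Big(\max_{[0,v]}Z\in[x,x'],\ Z\le f\text{ on }(v,w]\Big)\le Cw^{H-1}(x'^\theta-x^\theta)\qquad\text{for }0\le x\le x'\le v^H .
\]
If moreover $x'\le cv^H$, this probability is at least $cw^{H-1}(x'^\theta-x^\theta)$.
\end{proposition}

\begin{proof}
Let $F(x)=\PP(Z\le x\text{ on }[0,v],\ Z\le f\text{ on }(v,w])$. For $0<x\le v^H$, put $u_x=x^{1/H}$. The probability $\PP(Z\le x\text{ on }[0,u_x])$ is a positive constant. By Slepian's inequality, removing the constraint on $[0,u_x)$ therefore changes $F(x)$ by a bounded factor. The remaining barrier has seminorm at most $\kappa+C$. Lemmas~\ref{lem:barrier} and~\ref{lem:zero} and scaling give
\[
F(x)\asymp(u_x/w)^{1-H}=w^{H-1}x^\theta .
\]
Fix a constant $\lambda>1$ such that $F(\lambda x)\ge2F(x)$ whenever $\lambda x\le v^H$. Since $\log F$ is concave, $F$ is locally Lipschitz on $(0,\infty)$ and almost everywhere
\[
\frac1{(\lambda-1)x}\log\frac{F(\lambda x)}{F(x)}\le\frac{F'(x)}{F(x)}\le\frac2x\log\frac{F(x)}{F(x/2)} .
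\]
Both claims follow by integration.
\end{proof}

\section{Smoothness of the density in the interior}\label{sec:int}

In this section and the next one, $(Y,K)$ is only assumed to be an adapted solution on an interval $[t-h,t]$ with $h\le1$.

\begin{proposition}\label{prop:int}
Let $E\in\F_{t-h}$. The restriction to $D$ of the measure $\PP(E,\,Y_t\in\cdot)$ has a density $p^E\in C^\infty(D)$, and for all $m\ge0$,
\[
|\nabla^mp^E(y)|\le C_m\PP(E)^{1/2}\big(\rho(y)\wedge h^H\big)^{-e-m}.
\]
\end{proposition}

\begin{proof}
Let $a=\rho(y)\wedge h^H$. Let $\chi$ be a smooth cutoff, equal to $1$ near $y$ and supported in the ball of centre $y$ and radius $a/2$, with $|\nabla^m\chi|\le C_ma^{-m}$. By Fourier inversion, it suffices to prove that
\begin{equation}\label{eq:fourier}
\big|\EE\big[\one_E\chi(Y_t)\exp(i\xi\cdot Y_t)\big]\big|\le C_N\PP(E)^{1/2}\lambda^{-N}
\end{equation}
when $\lambda:=(a|\xi|)^{1/4}$ exceeds a large constant.

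Define $u\le h$ by $u^H=a\lambda^{-2}$, and put $s=t-u$. Take $\zeta$ and $B^\circ$ from Lemma~\ref{lem:resample}, and let $\BB^\circ=T_{-u^H\zeta\psi_{s,u}}\BB$ on $[s,t]$. By (R1) and (R2), $\BB^\circ$ is the limit of the lifted interpolations of $B^\circ$. Hence $\zeta$ is independent of $\F_s\vee\sigma(\BB^\circ)$. For $z\in\R^d$, let $F(z)$ be the value at time $t$ of the solution to the unreflected equation
\[
dy_r=b(y_r)\,dr+\sigma(y_r)\,d\BB^\circ_r+\sigma(y_r)z\,d\psi_{s,u}(r),\qquad y_s=Y_s .
\]

Consider the event $E^\circ=E\cap\{|Y_s-y|\le\frac34a,\ \tn{\BB^\circ}_{[s,t]}\le\lambda u^H\}$. On $E^\circ\cap\{|\zeta|\le2\lambda\}$ we have $\Lambda_{s,t}\le Ca/\lambda$. By \eqref{eq:ap1}, $Y$ then does not touch $\partial D$ during $[s,t]$, so $Y_t=F(u^H\zeta)$.

Let $\vartheta$ be a smooth cutoff on $\R^d$, equal to $1$ on the unit ball and supported in the ball of radius $2$. Suppose that $\Lambda_{s,t}+u^H|\zeta|\le c\lambda u^H$ with $c$ small. Then
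\begin{equation}\label{eq:replace}
\one_E\chi(Y_t)\exp(i\xi\cdot Y_t)=\one_{E^\circ}\vartheta(\zeta/\lambda)\,\chi(F(u^H\zeta))\exp\big(i\xi\cdot F(u^H\zeta)\big),
\end{equation}
both sides being zero if $|Y_s-y|>\frac34a$. By \eqref{eq:tail} and the Cauchy--Schwarz inequality, the remaining part of $E$ has probability at most $C_N\PP(E)^{1/2}\lambda^{-N}$.

It remains to integrate the right-hand side of \eqref{eq:replace} in $\zeta$. Work on $E^\circ$, with $|z|\le2\lambda u^H\le1$. Treating $z$ as an additional constant coordinate and applying (R3), we see that the derivatives of $F$ are bounded by constants. Let $J$ be the Jacobian of the flow driven by $(T_{z\psi_{s,u}}\BB^\circ,r)$, a rough path of norm $O(\lambda u^H)$. Duhamel's formula gives
\[
DF(z)=\int_s^tJ_{t\leftarrow r}\,\sigma(y_r)\,d\psi_{s,u}(r)=\sigma(Y_s)+O(1/\lambda).
\]
Since $|\xi|u^H=\lambda^2$, the phase in \eqref{eq:replace} is $\lambda^2\phi(\zeta)$, where $\phi$ has bounded derivatives of all orders. By ellipticity, the derivative of $\phi$ in the direction of $\sigma(Y_s)^T\xi$ is at least $c$. The amplitude, including the Gaussian density of $\zeta$, has derivatives bounded in $L^1$. So $N$ integrations by parts in that direction give the bound $C_N\PP(E)\lambda^{-2N}$, and \eqref{eq:fourier} follows.
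\end{proof}

\section{The density near the boundary}\label{sec:bdry}

We prove here the following two estimates. Recall that $p^E$ was defined in Proposition~\ref{prop:int}.

\begin{proposition}\label{prop:upper}
One has $\PP(Y_t\in\partial D)=0$. For every $E\in\F_{t-h}$, $p^E\le C\,\PP(E)^{1/4}\omega_h$ on $D$.
\end{proposition}

\begin{proposition}\label{prop:lower}
There are $h_0,\eps_0,\pi_0\in(0,\frac12)$ with the following property. If $h\le h_0$, if $y\in D$ satisfies $\rho(y)h^{-H}\notin(\eps_0,1/\eps_0)$, and if $\PP(|Y_{t-h}-y|\le h^H)\ge1-\pi_0$, then $p_t(y)\ge c\,\omega_h(y)$.
\end{proposition}

In Subsection~\ref{ss:rot}, the solution is expanded backwards from time $t$ in terms of a rotated fBm. In Subsection~\ref{ss:cond}, the persistence estimates are made conditional on the past, which shows that the expansion remains accurate on a persistence event. The tangential coordinates are treated in Subsection~\ref{ss:tan}. The two propositions are then proven in Subsections~\ref{ss:up} and~\ref{ss:low}.

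\subsection{Rotation of the noise}\label{ss:rot}

Fix $y_*\in\partial D$, and let $V$ be the closed ball of centre $y_*$ and small constant radius $\bar r$. For $y\in V$ set
\[
\Psi(y)=\Big(\rho(y),\ P\big(y-\rho(y)\nabla\rho(y)-y_*\big)\Big)\in\R\times\R^{e-1},
\]
where $P$ is the orthogonal projection on the tangent space at $y_*$. Uniformly in $y_*$, the map $\Psi$ is bi-Lipschitz with bounded derivatives. It satisfies $\Psi(y_*+a\nu(y_*))=a\eo$, and $D\Psi\,\nu=\eo$ on $\partial D\cap V$, where $\eo$ is the first basis vector.

By the Gram--Schmidt procedure, write $D\Psi\,\sigma=AO$ on $V$. Here $A$ is an $e\times e$ lower triangular matrix with positive diagonal, and $OO^T=I_e$. The maps $A$, $A^{-1}$ and $O$ are bounded and Lipschitz. We extend $\Psi,A,O$ to $\R^e$ by composing them with the projection on $V$.

Define $d\widetilde W_r=O(Y_r)\,dW_r$ for $r\in[t-h,t]$, and $d\widetilde W_r=O(y_*)\,dW_r$ otherwise. By L\'evy's theorem, $\widetilde W$ is an $e$-dimensional $(\F_r)$-Brownian motion. Let $\widetilde B$ be the fBm it generates, and put
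\[
t_k=t-h2^{-k},\qquad\varpi=h^{4\gamma}+\big(1\wedge|Y_{t_0}-y_*|\big)\le2 .
\]

\begin{lemma}\label{lem:comm}
There are $\F_{t_{k+1}}$-measurable variables $N_k$, $k\ge0$, with $\EE N_k^q\le C_q$ for all $q\geq1$, such that for $t_k\le s\le s'\le t_{k+1}$,
\[
\Lambda_{t_k,t_{k+1}}+|\delta\widetilde B_{s,s'}|\le N_kh^H2^{-kH},\qquad
|\delta\widetilde B_{s,s'}-O(Y_{t_k})\delta B_{s,s'}|\le\varpi N_kh^H2^{-k(H+4\gamma)} .
\]
\end{lemma}

The proof is in Appendix~\ref{app}. We now reverse time and rescale. For $u\in[0,1]$, let
\[
X_u=h^{-H}\Psi(Y_{t-hu}),\qquad\ZZ_u=h^{-H}\delta\widetilde B_{t-hu,t},\qquad\ell_u=h^{-H}|K|_{t-hu,t}.
\]
Then $\ZZ$ is a standard $e$-dimensional fBm, and we write $Z$ for its first component. We also write $X_u=(X_u^1,X_u')\in\R\times\R^{e-1}$. For $M\ge1$ and $m\ge0$, define
\[
\Omega_m=\{|Y_{t_m}-y_*|\le\bar r/2\}\cap\{N_k\le M2^{\gamma k}\text{ for all }k\ge m\}.
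\]

\begin{lemma}\label{lem:exp}
There is $c_1>0$ such that the following holds on $\Omega_m$ when $Mh^H\le c_1$. The path $Y$ stays in $V$ during $[t_m,t]$, and for $u\le2^{-m}$ and $r\in[t-hu,t]$,
\begin{equation}\label{eq:exp}
|X_0-X_u-A(Y_r)\ZZ_u-\ell_u\eo|\le\Theta\,u^{H+2\gamma},\qquad\Theta:=C\varpi M^2 .
\end{equation}
\end{lemma}

\begin{proof}
For $k\ge m$ we have $\Lambda_{t_k,t_{k+1}}\le Mh^H2^{-k(H-\gamma)}\le c_0$. By \eqref{eq:ap1},
\begin{equation}\label{eq:osc}
\sup_{s\in[t_k,t]}|Y_s-Y_t|\le CMh^H2^{-k(H-\gamma)},
\end{equation}
so $Y$ stays in $V$. Let $t_k\le s\le s'\le t_{k+1}$. Taylor's formula, \eqref{eq:ap1}, \eqref{eq:ap2} and $D\Psi\,\nu=\eo$ give
\[
\big|\delta\Psi(Y)_{s,s'}-(AO)(Y_{t_k})\delta B_{s,s'}-|K|_{s,s'}\eo\big|\le C\big(\Lambda_{t_k,t_{k+1}}^2+h2^{-k}\big).
\]
By Lemma~\ref{lem:comm} and the definition of $\gamma$, it follows that
\[
\big|\delta\Psi(Y)_{s,s'}-A(Y_{t_k})\delta\widetilde B_{s,s'}-|K|_{s,s'}\eo\big|\le C\varpi M^2h^H2^{-k(H+2\gamma)}.
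\]
If $t-hu\in[t_j,t_{j+1})$, we sum these inequalities over $k\ge j$. By \eqref{eq:osc}, replacing each $A(Y_{t_k})$ by $A(Y_r)$ costs at most $CM^2h^{2H}2^{-2j(H-\gamma)}$ in total. This is also bounded by $\Theta h^Hu^{H+2\gamma}$.
\end{proof}

Put $a=A_{11}(Y_t)$ and $a_*=A_{11}(y_*)$. Since $A$ is lower triangular and $X_u^1,\ell_u\ge0$, the first coordinate of \eqref{eq:exp} gives, on $\Omega_m$ and for $u\le2^{-m}$,
\begin{equation}\label{eq:normal1}
aZ_u\le X_0^1+\Theta u^{H+2\gamma}.
\end{equation}
If $t-hu$ is the last contact with $\partial D$ up to time $t$, then $X_u^1=\ell_u=0$, and therefore
\begin{equation}\label{eq:normal2}
X_0^1\le aZ_u+\Theta u^{H+2\gamma}.
\end{equation}

\subsection{Conditional persistence estimates}\label{ss:cond}

For $\eps\in(0,1]$, let $v\le1$ be the power of $2$ determined by the first condition below, and let $r$ satisfy the second:
\begin{equation}\label{eq:param}
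v^{H+\gamma}\le\eps<(2v)^{H+\gamma},\qquad\eps v^{\gamma/2}\le r\le\eps .
\end{equation}
Then $v^{H+2\gamma}\le r$ and $\eps^2\le2r$. Set $\Pi=r\eps^{\theta-1}$, and note that $\Pi\ge c\eps^{\theta+1}$. Given a constant $C_1\geq1$ and $\bar x\in[\eps/C_1,C_1\eps]$, define the increasing sequence of events
\[
G_m=\Big\{\big|\max_{[0,v]}Z-\bar x\big|\le C_1r\Big\}\cap\Big\{Z_u\le C_1u^{H+\gamma}\text{ for }v<u\le2^{-m}\Big\}.
\]
In this subsection and the next one, constants may depend on $C_1$.

\begin{lemma}\label{lem:cond}
There are $\F_{t_k}$-measurable variables $\xi_k\ge1$, with $\EE\xi_k^q\le C_q$ for all $q\geq1$, such that
\begin{gather}
\PP(G_k\mid\F_{t_k})\le C(2^k\xi_k)^C\,\Pi,\label{eq:cond1}\\
\PP\Big(\max_{[0,2^{-k-1}]}Z\le C_1\eps\Bigm|\F_{t_k}\Big)\le C\xi_k(2^{kH}\eps)^\theta.\label{eq:cond2}
\end{gather}
\end{lemma}

\begin{proof}
Let $S_u=\EE[Z_u\mid\F_{t_k}]$, the part of the Wiener integral defining $Z_u$ which comes from times before $t_k$. The process $Z-S$ is independent of $\F_{t_k}$, and $S$ is a smooth Gaussian process on $[0,2^{-k-1}]$ with $S_0=0$. By scaling,
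\[
\xi_k=1+2^{-k(1-H)}\sup_{[0,2^{-k-1}]}|\dot S|
\]
has a law independent of $k$ and $h$, with finite moments. Put $w=2^{-k-1}\xi_k^{-1/(1-H)}$.

Let $\widehat S$ be a copy of $S$, independent of everything else. Then $\widehat Z=Z-S+\widehat S$ is an fBm independent of $\F_{t_k}$. On an event of probability at least $\frac12$ which depends only on $\widehat S$,
\[
|\widehat Z_u-Z_u|\le Cw^{H-1}u\qquad\text{for }u\le w .
\]
At the cost of a factor $2$, we may thus transfer the constraints to $\widehat Z$ with this additional margin. The margin has bounded seminorm $[\cdot]_{(0,w]}$.

For \eqref{eq:cond2}, Lemmas~\ref{lem:barrier} and~\ref{lem:zero} on $[\eps^{1/H},w]$ give the bound $Cw^{H-1}\eps^\theta$. This bound is trivial if $w<\eps^{1/H}$. It is the claimed one because $H\theta=1-H$.

For \eqref{eq:cond1} we may assume that $\eps$, and hence $\eps v^{-H}$, is small. Suppose first that $w^{H-1}v\le r$, which implies $v\le w$. The transferred constraints are
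\[
\big|\max_{[0,v]}\widehat Z-\bar x\big|\le Cr,\qquad\widehat Z_u\le C_1u^{H+\gamma}+Cw^{H-1}u\quad\text{on }(v,w].
\]
By Proposition~\ref{prop:window}, their probability is at most $Cw^{H-1}\big((\bar x+Cr)^\theta-(\bar x-Cr)_+^\theta\big)\le Cw^{H-1}\Pi$. In the other case, $w^{H-1}>r/v\ge\eps^{-\gamma}$. The right-hand side of \eqref{eq:cond1} then exceeds $1$ if $C$ is large.
\end{proof}

Let $E\in\F_{t_m}$ and $k\ge m$. Condition on $\F_{t_m}$ for the first bound below, and on $\F_{t_{k+1}}$ for the second. By \eqref{eq:cond1} and the inequalities of H\"older and Markov, for every $M\geq1$,
\begin{gather}
\PP(E\cap G_m)\le C2^{Cm}\PP(E)^{1/2}\Pi,\label{eq:EG}\\
\PP\big(E\cap G_m\cap\{N_k>M2^{\gamma k}\}\big)\le C_NM^{-1}2^{-Nk}\PP(E)^{1/2}\Pi.\label{eq:EGbad}
\end{gather}

\subsection{The tangential coordinates}\label{ss:tan}

Fix a Lipschitz probability density $\chi$ on $\R^{e-1}$, supported in the unit ball and positive on the closed ball of radius $\frac12$. Put $r_j=2^{-j(H+\gamma)}$ and $\chi_j=r_j^{1-e}\chi(\cdot/r_j)$.

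Let $\widehat X_j$ consist of the last $e-1$ coordinates of $X_{2^{-j}}+A(Y_{t_j})\ZZ_{2^{-j}}$, and let $\mathcal A_j=\F_{t_j}\vee\sigma(\widetilde W^1)$. The increments of $\widetilde W^2,\dots,\widetilde W^e$ after $t_j$ are independent of $\mathcal A_j$, and the lower right block of $A$ has a bounded inverse. Hence, given $\mathcal A_j$, the vector $\widehat X_j$ is Gaussian with covariance between $c2^{-2jH}I$ and $C2^{-2jH}I$. We denote its conditional mean by $\overline X_j$. If $e=1$, there are no tangential coordinates, and the densities below are simply probabilities.

\begin{lemma}\label{lem:tan}
Let $E\in\F_{t_m}$, and let $G\subset G_m$ be $\sigma(Z)$-measurable. Assume that $Mh^H\le c_1$, and that $\varpi M^2\le2$ on $E$. Put $\Gamma=E\cap G\cap\Omega_m$ and $f_j(z)=\EE[\one_\Gamma\chi_j(X_0'-z)]$. Then $\PP(\Gamma,\,X_0'\in\cdot)$ has a continuous density $f$, and for $j\ge m$,
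\[
\|f\|_\infty+2^{\gamma j}\|f-f_j\|_\infty\le C2^{Cm}\PP(E)^{1/2}\Pi ,
\]
where $C$ does not depend on $M$.
\end{lemma}

\begin{proof}
Write $\Pi'=\PP(E)^{1/2}\Pi$. Define $\Gamma_j$ like $\Gamma$, but keeping the conditions on $N_k$ only for $m\le k<j$. Then $\Gamma\subset\Gamma_j$ and $\Gamma_j\in\mathcal A_j$. By \eqref{eq:EGbad} and \eqref{eq:exp},
\begin{equation}\label{eq:tan1}
\PP(\Gamma_j\setminus\Gamma)\le C2^{-\gamma j}r_j^{e-1}\Pi',\qquad|X_0'-\widehat X_j|\le C2^{-\gamma j}r_j\quad\text{on }\Gamma .
\end{equation}
A covering by balls of radius $r_j/2$ gives
\begin{equation}\label{eq:tan2}
\PP(\Gamma,\,|X_0'-z|\le\lambda)\le C\lambda^{e-1}\|f_j\|_\infty\qquad\text{for }\lambda\ge r_j .
\end{equation}

The function $\Delta_j=\chi_{j+1}-\chi_j$ is supported in the ball of radius $r_j$. It is bounded by $Cr_j^{1-e}$ and has Lipschitz constant at most $Cr_j^{-e}$. By \eqref{eq:tan1} and \eqref{eq:tan2},
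\[
\big|f_{j+1}(z)-f_j(z)-\EE[\one_{\Gamma_j}\Delta_j(\widehat X_j-z)]\big|\le C2^{-\gamma j}(\|f_j\|_\infty+\Pi').
\]

Let $\eta_j(z)=2^{jH(e-1)}(1+2^{jH}|z|)^{-e}$. Since $\int\Delta_j=0$ and $2^{jH}r_j=2^{-\gamma j}$, the gradient bound for the conditional Gaussian density yields
\[
\big|\EE[\Delta_j(\widehat X_j-z)\mid\mathcal A_j]\big|\le C2^{-\gamma j}\eta_j(\overline X_j-z)\le C2^{-\gamma j}\,\EE[\eta_j(\widehat X_j-z)\mid\mathcal A_j].
\]
On $\Gamma$ we have $\eta_j(\widehat X_j-z)\le C\eta_j(X_0'-z)$. Summing \eqref{eq:tan2} over dyadic annuli, and using \eqref{eq:tan1} on $\Gamma_j\setminus\Gamma$, we get $\EE[\one_{\Gamma_j}\eta_j(\widehat X_j-z)]\le C(\|f_j\|_\infty+\Pi')$. Altogether,
\[
\|f_{j+1}-f_j\|_\infty\le C2^{-\gamma j}(\|f_j\|_\infty+\Pi').
\]
By \eqref{eq:EG}, $\|f_m\|_\infty\le C2^{Cm}\Pi'$. As $\prod_j(1+C2^{-\gamma j})<\infty$, the same bound holds for all $f_j$, $j\ge m$. Hence $f_j$ converges uniformly at the stated rate. The limit is the required density, since $(\chi_j)$ is an approximate identity.
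\end{proof}

\subsection{Upper bound (Proof of Proposition~\ref{prop:upper})}\label{ss:up}

By \eqref{eq:weight}, we may shorten the interval and assume that $h$ is below a small constant. Take $M=1$, so that $\Theta\le C$. Let
\[
\U(z,r)=\{|Y_t-y_*|\le\bar r/4,\ |X_0-z|\le r\},\qquad\mathcal C=\{Y\text{ hits }\partial D\text{ during }[t-hv,t]\}.
\]

\noindent\textbf{Step 1: paths with a recent contact.} We claim that, under \eqref{eq:param},
\begin{gather}
\PP(E\cap\U(0,\eps))\le C\,\PP(E)^{1/4}\eps^{\theta+e-1},\label{eq:ball}\\
\PP(E\cap\U(\eps\eo,r)\cap\mathcal C)\le C\,\PP(E)^{1/4}r^e\eps^{\theta-1}.\label{eq:contact}
\end{gather}
Let $m_*$ be the smallest $m$ such that $N_k\le2^{\gamma k}$ for all $k\ge m$. It is almost surely finite. Put $E_0=E$ and $E_m=E\cap\{N_{m-1}>2^{\gamma(m-1)}\}$. Then
\[
E\cap\{m_*=m\}\subset E_m\in\F_{t_m},\qquad\PP(E_m)\le C_N\PP(E)^{1/2}2^{-Nm}.
\]
The values of $m_*$ with $2^{-m_*}<v$ contribute at most $C_N\PP(E)^{1/2}v^N$, which is negligible.

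Suppose that $m_*=m$ with $2^{-m}\ge v$, and that $\U(0,\eps)$ or $\U(\eps\eo,r)$ occurs. The bound \eqref{eq:osc} uses only the conditions on $N_k$, so $\Omega_m$ occurs. Since $X_0^1\le2\eps$, \eqref{eq:normal1} gives
\[
\max_{[0,v]}Z\le C\eps,\qquad Z_u\le Cu^{H+\gamma}\quad\text{for }v<u\le2^{-m}.
\]
On $\U(0,\eps)$, the event $G_m$ thus occurs with $r=\bar x=\eps$ and a suitable $C_1$.

On $\U(\eps\eo,r)\cap\mathcal C$, \eqref{eq:normal1} and \eqref{eq:normal2} give $|a\max_{[0,v]}Z-X_0^1|\le Cv^{H+2\gamma}\le Cr$. Moreover $|a-a_*|\le C\eps$ and $\eps^2\le2r$. Hence $G_m$ occurs with $\bar x=\eps/a_*$.

In both cases, Lemma~\ref{lem:tan} bounds the contribution of $\{m_*=m\}$ by $C2^{Cm}\PP(E_m)^{1/2}\Pi\,r^{e-1}$. Summing over $m$ proves the claim.

A bounded part of $\partial D$ is covered by $O(\eps^{1-e})$ balls of radius $c\eps h^H$, for fixed $h$. Since $\theta>0$, \eqref{eq:ball} implies $\PP(Y_t\in\partial D)=0$.

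\medskip
\noindent\textbf{Step 2: paths without a recent contact.} We show that \eqref{eq:contact} also holds with $\mathcal C^c$ in place of $\mathcal C$. Write $v=2^{-k}$ and let $\lambda=v^{-\gamma/(\theta+e)}$. Up to a subset of $E$ of probability at most $C_N\PP(E)^{1/2}v^N$, we may assume that
\[
m_*\le k,\qquad\xi_k\le\lambda,\qquad\Lambda_{t_k,t}\le\lambda(hv)^H .
\]
On $E\cap\U(\eps\eo,r)\cap\mathcal C^c$ we have $\ell_v=0$. By \eqref{eq:ap1}, \eqref{eq:normal1} and \eqref{eq:exp}, the following three events then occur:
\begin{gather*}
E'=E\cap\{\xi_k\le\lambda,\ |Y_{t_k}-y_*|\le C\lambda(hv)^H\},\qquad E''=\Big\{\max_{[0,v/2]}Z\le C\eps\Big\},\\
E'''=\{|X_v+A(Y_{t_k})\ZZ_v-\eps\eo|\le Cr\}.
\end{gather*}
Apply Lemma~\ref{lem:resample} to $\widetilde W$, with $s=t_k$ and $u=hv$. Since $\psi_{s,u}$ is constant on $[t_{k+1},t]$, the events $E'$ and $E''$ depend only on $\F_{t_k}$ and $\widetilde B^\circ$. On the other hand, $\ZZ_v=h^{-H}\widetilde B^\circ_t+v^H\zeta$. Integrating in $\zeta$ and then using \eqref{eq:cond2}, we obtain
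\[
\PP(E'\cap E''\cap E''')\le C(rv^{-H})^e\,\lambda(\eps v^{-H})^\theta\,\PP(E').
\]
On $E'\cap\{\Lambda_{t_k,t}\le\lambda(hv)^H\}$, the event $\U(0,C\lambda v^H)$ occurs. So \eqref{eq:ball} and \eqref{eq:tail} give
\[
\PP(E')\le C\,\PP(E)^{1/4}(\lambda v^H)^{\theta+e-1},
\]
a bound which is trivial if $C\lambda v^H>1$. The product is at most $C\,\PP(E)^{1/4}r^e\eps^\theta v^{-H-\gamma}$. By \eqref{eq:param}, this is the required bound.

\medskip
\noindent\textbf{Step 3: from averages to pointwise values.} If $\rho(y)\ge h^H$, Proposition~\ref{prop:int} gives the result. Otherwise write $\rho(y)=\eps h^H$, and take for $y_*$ the projection of $y$ on $\partial D$. Let $q(z)=h^{eH}p^E(y+h^Hz)$, and let $\tilde r=c\,\eps v^{\gamma/4}$ with $c$ small.

By Steps 1 and 2 with $r=\eps v^{\gamma/4}$, the average of $q$ over $\{|z|\le\tilde r\}$ is at most $C\,\PP(E)^{1/4}\eps^{\theta-1}$. On this ball, Proposition~\ref{prop:int} gives $\tilde r^N|\nabla^Nq|\le C_N\PP(E)^{1/2}\eps^{-e}v^{N\gamma/4}$. By Taylor's formula and the equivalence of norms on polynomials of degree less than $N$,
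\[
\sup_{|z|\le\tilde r}\big(q+\tilde r|\nabla q|\big)\le C_N\Big(\tilde r^{-e}\int_{|z|\le\tilde r}q+\tilde r^N\sup_{|z|\le\tilde r}|\nabla^Nq|\Big).
\]
Taking $N$ large, we conclude that
\begin{equation}\label{eq:grad}
\sup_{|z|\le\tilde r}\big(q+\tilde r|\nabla q|\big)\le C\,\PP(E)^{1/4}\eps^{\theta-1}.
\end{equation}
At $z=0$ this is the desired estimate. \qed

\subsection{Lower bound (Proof of Proposition~\ref{prop:lower})}\label{ss:low}

Let $E=\{|Y_{t-h}-y|\le h^H\}$, $\eps=\rho(y)h^{-H}$ and $q(z)=h^{eH}p_t(y+h^Hz)$.

In Steps 1 to 3 we assume $\eps\le\eps_0$. Let $y_*$ be the projection of $y$ on $\partial D$, and take $r=\eps v^{\gamma/2}$. On $E$,
\[
X_1^1\le2,\qquad|X_1|\le C,\qquad\varpi\le3h^{4\gamma}.
\]
The constant $h_0$ will be chosen after $M$. We may therefore assume that $Mh^H\le c_1$, and that $\varpi M^2\le2$ and $\Theta\le CM^2h^{4\gamma}\le1$ on $E$.

\medskip
\noindent\textbf{Step 1: the normal coordinate.} With $C_2=4/\inf A_{11}$, let
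\[
G=\Big\{\big|\max_{[0,v]}Z-\eps/a_*\big|\le r\Big\}\cap\Big\{Z_u\le-C_2u^{H+\gamma}\text{ for }v<u\le1\Big\}.
\]
Then $G\subset G_0$ for a suitable $C_1$. For $\eps_0$ small, Proposition~\ref{prop:window} gives $\PP(G)\asymp\Pi$.

On $\Gamma=E\cap G\cap\Omega_0$, the path touches $\partial D$ during $[t-h,t]$. Otherwise $\ell_1=0$, and \eqref{eq:exp} would give $X_0^1\le2-4+1<0$. Let $t-hu$ be the last contact. If $u>v$, \eqref{eq:normal2} gives $X_0^1<0$ again. So $u\le v$, and \eqref{eq:normal1}--\eqref{eq:normal2} yield $|X_0^1-a\max_{[0,v]}Z|\le r$.

If in addition $|X_0'|\le r$, then $|X_0|\le C\eps$, so $|a-a_*|\le C\eps$ and $|X_0-\eps\eo|\le Cr$. Thus
\begin{equation}\label{eq:incl}
\Gamma\cap\{|X_0'|\le r\}\subset\{|Y_t-y|\le Crh^H\}.
\end{equation}

\noindent\textbf{Step 2: the tangential coordinates.} Fix $\pi_0$ so small that $\PP(G\setminus E)\le\PP(G)/4$. This is possible by \eqref{eq:EG} applied to $E^c$. Using \eqref{eq:EGbad}, fix $M'$ such that
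\[
\PP\big(G\cap\{N_k>M'2^{\gamma k}\text{ for some }k\}\big)\le\PP(G)/4 .
\]
If $N_k\le M'2^{\gamma k}$ for all $k$, then $|\ZZ_1|\le CM'$. Hence $\PP(E\cap G,\,|\widehat X_0|\le CM')\ge\PP(G)/2$.

There is a constant $M''$ such that $\PP(|\widehat X_0|\le CM'\mid\mathcal A_0)\le\frac14$ when $|\overline X_0|>M''$. As $E\cap G\in\mathcal A_0$, it follows that $\PP(E\cap G,\,|\overline X_0|\le M'')\ge\PP(G)/4$. On this event, the conditional density of $\widehat X_0$ is bounded below on the ball of radius $2$. Therefore
\[
\EE[\one_{E\cap G}\chi_j(\widehat X_0-z)]\ge c_2\Pi\qquad\text{for all }|z|\le1\text{ and }j\ge0,
\]
where $c_2$ does not depend on $M$ or $j$.

We now restrict to $\Omega_0$ by \eqref{eq:EGbad}, replace $\widehat X_0$ by $X_0'$ by \eqref{eq:exp}, and replace $f_j$ by $f$ by Lemma~\ref{lem:tan}. This gives
\[
f(z)\ge\big(c_2-Cr_j^{1-e}M^{-1}-Cr_j^{-e}M^2h^{4\gamma}-C2^{-\gamma j}\big)\Pi .
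\]
Choose $j$ large, then $M$ large, then $h_0$ small. We obtain $f\ge c_2\Pi/2$ on the unit ball.

\medskip
\noindent\textbf{Step 3: conclusion near the boundary.} By Step 2 and \eqref{eq:incl}, the average of $q$ over $\{|z|\le Cr\}$ is at least $c\eps^{\theta-1}$. By \eqref{eq:grad}, applied to the whole probability space, the oscillation of $q$ on this ball is at most
\[
C(r/\tilde r)\eps^{\theta-1}\le Cv^{\gamma/4}\eps^{\theta-1}.
\]
For $\eps_0$ small, it follows that $q(0)\ge c\eps^{\theta-1}$.

\medskip
\noindent\textbf{Step 4: the case $\eps\ge1/\eps_0$.} Let $\widehat Y=h^{-H}(Y_{t-h}-y+\sigma(Y_{t-h})\delta B_{t-h,t})$. Given $\F_{t-h}$, this vector is Gaussian with covariance between $cI$ and $CI$. Its conditional mean is bounded by $C$ on a part of $E$ of probability at least $\frac14$. Hence $\PP(E,\,|\widehat Y|\le r)\ge cr^e$ for all $r\le1$.

On $E\cap\{\Lambda_{t-h,t}\le Mh^H\}$ there is no contact with $\partial D$, provided $h_0$ and $\eps_0$ are small in terms of $M$. On this event, \eqref{eq:ap2} gives $|h^{-H}(Y_t-y)-\widehat Y|\le CM^2h^{4\gamma}$. Given $r$, we can thus choose $M$ by \eqref{eq:tail}, and then $h_0$ and $\eps_0$, so that the average of $q$ over $\{|z|\le2r\}$ is at least a constant independent of $r$. By Proposition~\ref{prop:int}, $|\nabla q|\le C$ on $\{|z|\le\frac12\}$. Taking $r$ small gives $q(0)\ge c$. \qed

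\section{Gaussian bounds (Proof of Theorems~\ref{th:main} and~\ref{th:long})}\label{sec:gauss}

The existence and smoothness of $p_t$ follow from Propositions~\ref{prop:int} and~\ref{prop:upper}. In the half-space case, constants may now depend on $T$.

\subsection{The upper bound}

Proposition~\ref{prop:upper} with $h=\tau$ gives $p_t\le C\omega_\tau$. This suffices if $t\ge1$ or $x=y$.

Otherwise put $\lambda=(1\wedge|x-y|)t^{-H}$ and $t_k=t-t2^{-k}$. For a small constant $c'$, let
\[
E_k=\{\Lambda_{t_k,t_{k+1}}>c'\lambda t^H2^{-kH/2}\}\in\F_{t_{k+1}}.
\]
By \eqref{eq:tail}, $\PP(E_k)\le C\exp(-c\lambda^22^{kH})$. If no $E_k$ occurs, then \eqref{eq:ap1} applies to each interval and gives $|Y_t-x|\le|x-y|/2$. Hence $p_t\le\sum_kp^{E_k}$ almost everywhere near $y$. Proposition~\ref{prop:upper} on $[t_{k+1},t]$, \eqref{eq:weight} and continuity yield
\[
p_t(y)\le C\omega_t(y)\sum_k2^{Ck}\exp(-c\lambda^22^{kH}).
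\]
For $\lambda\ge1$ this is at most $C\omega_t(y)\exp(-c\lambda^2)$. For $\lambda<1$ the same bound follows from $p_t\le C\omega_t$. Since $|x-y|$ is bounded, $\lambda\asymp|x-y|t^{-H}$, and the upper bound is proven.

\subsection{The lower bound}

Choose $\Delta\in[\tau^H,C]$ such that
\begin{equation}\label{eq:Delta}
\PP(|Y_s-y|\le\Delta)\ge1-\pi_0/2\qquad\text{for all }s\le t .
\end{equation}
If $D$ is bounded and $t\ge1$, we take $\Delta=1+\operatorname{diam}D$, whatever the initial condition. In the other cases we take $\Delta=|x-y|+C\tau^H$. This satisfies \eqref{eq:Delta} by \eqref{eq:ap1} and \eqref{eq:tail}, after cutting $[0,t]$ into a bounded number of short intervals. Set $\Xi=\Delta\tau^{-H}\ge1$. It remains to show that
\begin{equation}\label{eq:goal}
p_t(y)\ge c\,\omega_\tau(y)\exp(-C\Xi^2).
\end{equation}
We steer the solution towards $y$ by an adapted shift of the noise, and then apply Proposition~\ref{prop:lower}.

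\medskip
\noindent\textbf{Step 1: the shift.} Let $\bar a$ and $c_3$ be small constants, to be fixed in Step 2. Decrease $h_0$ so that $h_0^H\le\bar a$. One of the two numbers $h=h_0\tau/2$ and $h=\eps_0^{2/H}h_0\tau/2$ satisfies $\rho(y)h^{-H}\notin(\eps_0,1/\eps_0)$. Fix such an $h$.

By \eqref{eq:tail}, there is a constant $c_4\le1$ such that $\Lambda\le c_3h^H$ with probability at least $1-\pi_0/2$ on any given interval of length $c_4h$. Put
\[
s_j=t-h-c_4h2^{-j},\qquad u_j=s_{j+1}-s_j,\qquad a_0=\Delta\wedge\bar a .
\]
Note that $h^H\le a_0\le C\Xi h^H$.

There is a constant $n_0$ such that any point of $\overline D$ within distance $\Delta$ of $y$ can be joined to $y$ by $n_0$ steps in $\overline D$, each of length at most $a_0$. This is clear if $\Delta\le\bar a$. Otherwise it follows from compactness and connectedness, or from convexity for the half-space. On $\{|Y_{s_0}-y|\le\Delta\}$, choose such a chain $y_0=Y_{s_0},\dots,y_{n_0}=y$ measurably in $Y_{s_0}$. Put $y_j=y$ for $j>n_0$, and for all $j$ outside this event.

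Let $a_j=a_02^{-(j-n_0)_+}$, and let $J$ be the first index with $a_J\le h^H/2$. Then $a_j>h^H/4$ for $j\le J$. With $\sigma^+=\sigma^T(\sigma\sigma^T)^{-1}$, define
\[
z_j=\sigma^+(Y_{s_j})(y_{j+1}-Y_{s_j})\one_{\{|y_{j+1}-Y_{s_j}|\le2a_j\}},\qquad
U=\sum_{j<J}z_j\psi_{s_j,u_j},\qquad\Phi=\sum_{j<J}z_j\varphi_{s_j,u_j}.
\]
The process $\Phi$ is adapted, and $g*\Phi=U$. By \eqref{eq:bump} and $H<1$,
\begin{equation}\label{eq:Phi}
\|\Phi\|_{L^2}\le C\sum_ja_ju_j^{-H}\le C\Xi,\qquad|\Phi_r|\le C\Xi h^{-1/2}\quad\text{for }r\ge t-h/2 .
\end{equation}

By Girsanov's theorem, $d\widehat W=dW-\Phi\one_{[s_0,t]}\,dr$ defines an $(\F_r)$-Brownian motion under an equivalent probability $\QQ$. This probability agrees with $\PP$ on $\F_{s_0}$, and
\begin{equation}\label{eq:girs}
\frac{d\PP}{d\QQ}=\exp\Big(-\int_{s_0}^t\Phi\cdot d\widehat W-\frac12\int_{s_0}^t|\Phi|^2dr\Big).
\end{equation}
Up to time $t$, the fBm generated by $\widehat W$ is $B-U$. By (R1) and (R2), its lift is $\widehat\BB=T_{-U}\BB$. Since $U$ is constant on $[t-h,t]$, the pair $(Y,K)$ is, under $\QQ$, an adapted solution driven by $\widehat\BB$ on that interval.

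\medskip
\noindent\textbf{Step 2: the shifted solution reaches $y$.} Let $\widehat\Lambda$ be defined from $\widehat\BB$. With $\QQ$-probability at least $1-\pi_0$,
\[
|Y_{s_0}-y|\le\Delta\qquad\text{and}\qquad\widehat\Lambda_{s_0,t-h}\le c_3h^H .
\]
On this event, we show by induction that $|Y_{s_j}-y_j|\le a_j$ for $j\le J$. Assume this for some $j<J$. Then the indicator in $z_j$ equals $1$, and $\Lambda_{s_j,s_{j+1}}\le Ca_j\le c_0$. For $r\in[s_j,s_{j+1}]$,
\[
Y_{s_j}+\sigma(Y_{s_j})\delta B_{s_j,r}=Y_{s_j}+\psi_{s_j,u_j}(r)(y_{j+1}-Y_{s_j})+O(c_3h^H).
\]
On a segment of length at most $2a_j$ with endpoints in $\overline D$, one has $\rho\ge-Ca_j^2$. Also $u_j\le\widehat\Lambda_{s_0,t-h}\le c_3h^H$. By \eqref{eq:ap2} and \eqref{eq:ap3},
\[
|Y_{s_{j+1}}-y_{j+1}|\le C(a_j^2+c_3h^H)\le a_j/2\le a_{j+1}
\]
if $\bar a$ and $c_3$ are small. This completes the induction.

On $[s_J,t-h]$ the path $U$ is constant, so $Y$ moves by at most $Cc_3h^H\le h^H/2$. Therefore $\QQ(|Y_{t-h}-y|\le h^H)\ge1-\pi_0$. By Proposition~\ref{prop:lower}, the density $\hat p$ of $Y_t$ under $\QQ$ satisfies $\hat p(y)\ge c_5\omega_h(y)$.

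\medskip
\noindent\textbf{Step 3: back to the original probability.} Let $t_k=t-h2^{-k}$, and set
\[
\mathcal M_0=\int_{s_0}^{t_1}\Phi\cdot d\widehat W,\qquad\mathcal M_k=\int_{t_k}^{t_{k+1}}\Phi\cdot d\widehat W\quad(k\ge1).
\]
By \eqref{eq:Phi}, the quadratic variation of the $k$-th integral is at most $C\Xi^22^{-k}$. The events $E_k=\{\mathcal M_k>\lambda\Xi2^{-k/4}\}\in\F_{t_{k+1}}$ therefore satisfy $\QQ(E_k)\le\exp(-c\lambda^22^{k/2})$. Apply Proposition~\ref{prop:upper} under $\QQ$ on $[t_{k+1},t]$. For a large constant $\lambda$,
\[
\sum_k\hat p^{E_k}\le C\omega_h\sum_k2^{Ck}\exp(-c\lambda^22^{k/2})\le\frac{c_5}2\,\omega_h\qquad\text{on }D .
\]
Outside $\bigcup_kE_k$, the derivative \eqref{eq:girs} is at least $\exp(-C\Xi^2)$. Hence
\[
p_t\ge\exp(-C\Xi^2)\Big(\hat p-\frac{c_5}2\,\omega_h\Big)
\]
almost everywhere in $D$, and everywhere by continuity. Evaluating at $y$ and using $h\asymp\tau$ gives \eqref{eq:goal}.

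This proves Theorem~\ref{th:main} and the bounds of Theorem~\ref{th:long}. These bounds compare the law of $Y_t$ with the fixed finite measure $\rho^{\theta-1}dy$ on $\overline D$, so they pass to weak limits. \qed

\appendix

\section{Proofs of the technical results}\label{app}

\subsection{\emph{A priori} estimates and existence}

\begin{proof}[Proof of Lemma~\ref{lem:apriori}]
Put $k=|K|_{s,t}$, and suppose first that $\Lambda+k\le c'$ for a small constant $c'$. By (R2) and (R3), for $r\in[s,t]$,
\[
|\delta Y_{s,r}-\sigma(Y_s)\delta B_{s,r}-\delta K_{s,r}|\le C\big((\Lambda+k)^2+t-s\big),\qquad|Y_r-Y_s|\le C(\Lambda+k).
\]
If $k>0$, let $r$ be the last contact time in $[s,t]$, and put $z=Y_s+\sigma(Y_s)\delta B_{s,r}$. The function $\rho$ is smooth near $\partial D$, and $\nabla\rho=\nu$ on $\partial D$. By Taylor's formula,
\[
0=\rho(Y_r)=\rho(z)+k+O\big((\Lambda+k)^2+t-s\big).
\]
Since $\rho(z)_-\le C\Lambda$ and $t-s\le\Lambda$, this gives $k\le C\Lambda$ when $c'$ is small.

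The same argument applies to $|K|_{s,t'}$ for $t'\in[s,t]$. If $c_0$ is small, continuity in $t'$ shows that $\Lambda+|K|_{s,t'}$ never reaches $c'$. The three estimates follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exist}]
Let $B^n$ be the linear interpolation of $B$ with mesh $2^{-n}$, and let $\BB^n$ be its lift. The reflected ordinary differential equation driven by $B^n$ has a unique solution $(Y^n,K^n)$ \cite{Saisho,AS}. Its restriction to $[0,t]$ is $\F_{t+2^{-n}}$-measurable.

By (R1) and \eqref{eq:ap1}, the laws of $(Y^n,|K^n|)$ are tight. By Skorokhod's representation theorem, we may assume that, along a subsequence, copies of $(W,\BB^n,Y^n,|K^n|)$ converge almost surely to a limit $(W,\BB,Y,k)$. Here $\BB$ is still the lift of the fBm generated by $W$.

The measure $dk$ is carried by $\{s:Y_s\in\partial D\}$, and $K^n$ converges locally uniformly to $K=\int\nu(Y)\,dk$. In particular $|K|=k$. Since the variations of $K^n$ are locally bounded, the convergence also holds in $q$-variation for every $q>1$. By (R2) and (R3), $(Y,K)$ is a solution.

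For $t'>t$, the increments of $W$ after $t'$ are independent of the past of $(Y,K)$ and of the increments of $W$ up to time $t$, because this property passes to the limit. Letting $t'\downarrow t$ shows that $W$ is a Brownian motion for the filtration generated by these data.
\end{proof}

\subsection{The error in the rotation}

\begin{proof}[Proof of Lemma~\ref{lem:comm}]
The first inequality follows from \eqref{eq:tail} and the fact that $\widetilde B$ is an fBm. For the second, let $\mathcal I_j=[t_j,t_{j+1}]$ for $j\ge0$, and $\mathcal I_{-1}=(-\infty,t_0]$. For $s\le s'$ in $\mathcal I_k$ and $-1\le j\le k$,
\begin{equation}\label{eq:kernel}
\|g_{s,s'}\|_{L^2(\mathcal I_j)}\le C|s'-s|^H2^{-(k-j)(1-H)} .
\end{equation}
For $j\ge k-1$ this follows from $\|g_{s,s'}\|_{L^2}=|s'-s|^H$. For $j\le k-2$, use $|g_{s,s'}(r)|\le C|s'-s|(s-r)^{H-3/2}$, together with $s-r\ge h2^{-j-2}$ on $\mathcal I_j$.

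Now decompose
\begin{align*}
\delta\widetilde B_{s,s'}-O(Y_{t_k})\delta B_{s,s'}
={}&\sum_{j=0}^k\int_{\mathcal I_j}g_{s,s'}(r)\big(O(Y_r)-O(Y_{t_j})\big)\,dW_r\\
&+\sum_{j=-1}^{k-1}\big(O(Y_{t_{j\vee0}})-O(Y_{t_k})\big)\int_{\mathcal I_j}g_{s,s'}\,dW\\
&+\big(O(y_*)-O(Y_{t_0})\big)\int_{\mathcal I_{-1}}g_{s,s'}\,dW .
\end{align*}
As $O$ is bounded and Lipschitz, \eqref{eq:ap1} gives $|O(Y_r)-O(Y_{t_j})|\le C\Lambda_{t_j,t}$ for $r\in[t_j,t]$. This has $L^q$ norm at most $C_qh^H2^{-jH}$. Apply the Burkholder--Davis--Gundy inequality to the first sum and H\"older's inequality to the second. By \eqref{eq:kernel}, for $q\geq2$ their $L^q$ norms are at most
\[
C_q|s'-s|^Hh^H\sum_{j=-1}^k2^{-jH}2^{-(k-j)(1-H)}\le C_q|s'-s|^Hh^{4\gamma}2^{-4\gamma k}.
\]
In the last term, the factor in front of the integral is bounded by $C\varpi$. Since $\varpi\ge h^{4\gamma}$, we obtain
\[
\big\|\varpi^{-1}\big(\delta\widetilde B_{s,s'}-O(Y_{t_k})\delta B_{s,s'}\big)\big\|_{L^q}\le C_q|s'-s|^H2^{-4\gamma k}.
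\]
The random variable on the left is the increment of a continuous $\F_{t_{k+1}}$-measurable process on $\mathcal I_k$. By Kolmogorov's criterion with $q>1/H$, its supremum over $s,s'$ has $L^q$ norm at most $C_qh^H2^{-k(H+4\gamma)}$. We take for $N_k$ the sum of the two normalised suprema in the statement.
\end{proof}

\end{document}
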